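\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\L}{\mathcal{L}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Amp}{Amp}
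\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Mab}{M}
\DeclareMathOperator{\En}{E}
\DeclareMathOperator{\Ric}{R}
\DeclareMathOperator{\J}{J}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Scal}{Scal}

\title{The shape of the cone of K-stable polarisations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a projective manifold without vector fields, the ample classes containing a constant scalar curvature K\"ahler metric form an open cone, whose rational points are the uniformly K-stable polarisations. We determine which sets occur as semialgebraic slices of such cones. Over $\overline{\Q}$, they are exactly the effectively open sets, that is, the unions of balls which an algorithm can list. In particular, the classes without a metric can form a copy of the Mandelbrot set, or fill most of a family in which every rational class is stable. The proof reduces K-stability of certain toric fibrations to an inequality for convex functions, and encodes Diophantine equations in that inequality.
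\end{abstract}

\maketitle

\section{Introduction}

The uniform Yau-Tian-Donaldson conjecture is now a theorem. By work of Chen-Cheng, Li, Boucksom-Jonsson, Darvas-Zhang and Trusiani, a polarised manifold $(Y,L)$ without vector fields admits a constant scalar curvature K\"ahler (cscK) metric exactly when it is uniformly K-stable \cite{CC,Li22,BJ4,DZ1,Tru}. The non-uniform conjecture, phrased through K-polystability, fails by an example of J. Liu; see \cite{TZ}. What remains is to say which polarisations are stable.

For anticanonically polarised Fano varieties this question is approached through the valuative criterion of Fujita and Li \cite{Fuj,Li17}. Dervan and Legendre began the corresponding theory for arbitrary polarisations. They extended the $\beta$-invariant and showed that it governs test configurations with integral central fibre \cite{DL}. Boucksom and Jonsson then extended $\beta$ to convex combinations of valuations \cite{BJ2}, which gives a complete criterion, though one they describe as impractical to test \cite{BJ4}.

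Any useful criterion should describe the \emph{cscK cone} of $Y$, by which we mean the set of classes in the ample cone $\Amp(Y)\subset N^1(Y)_{\R}$ containing a cscK metric. Its basic known property is openness, due to LeBrun-Simanca \cite{LS}, with algebraic counterparts due to Y. Liu and Boucksom-Jonsson \cite{YL,BJ2}. In the classical explicit examples, existence of a canonical metric is a semialgebraic condition on the class \cite{ACGT}. One might therefore hope for a description by walls, as in variation of GIT.

Our main result determines what can actually happen. Call $U\subset[0,1]^d$ \emph{effectively open} if it is the intersection of the cube with the union of a recursively enumerable family of open balls with rational centres and radii. Call a map \emph{$\Q$-semialgebraic} if its graph is defined by a finite Boolean combination of polynomial inequalities with rational coefficients.

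\begin{theorem}\label{thm:main}
For a subset $U\subset[0,1]^d$, the following are equivalent.
\begin{enumerate}[(i)]
\item $U$ is effectively open.
\item There are a smooth projective variety $Y$, defined over $\overline\Q$ and with $H^0(Y,T_Y)=0$, and a continuous injective $\Q$-semialgebraic map $[0,1]^d\to\Amp(Y)$, $\theta\mapsto L_\theta$, such that
$$U=\{\theta\ |\ L_\theta\text{ contains a cscK metric}\}.$$
\end{enumerate}
In (ii) one can arrange that the metrics are scalar-flat. One can also arrange that, for rational $\theta$, the class $L_\theta$ is rational and K-semistable, and is uniformly K-stable if and only if $\theta\in U$.
\end{theorem}

Thus computability is the only constraint on these slices beyond openness. The statement parallels the Davis-Putnam-Robinson-Matiyasevich theorem, which identifies Diophantine sets with recursively enumerable ones \cite{Dav}, and which we use. It can also be viewed as a Murphy's law in the sense of Vakil \cite{Vak}. We record some consequences.

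\begin{corollary}\label{cor:intro}
There is a single smooth projective variety $Y$ without vector fields with the following properties.
\begin{enumerate}[(i)]
\item In some two-parameter semialgebraic family of ample classes, the parameters without a cscK metric form a rescaled Mandelbrot set.
\item The cscK cone of $Y$ is not definable in any o-minimal structure.
\item For every $\delta>0$ there is a semialgebraic family $(L_\theta)_{\theta\in[0,1]}$ in which every algebraic parameter admits a cscK metric, although the parameters which do so have measure less than $\delta$.
\item No algorithm decides which polarisations of $Y$ are uniformly K-stable.
\end{enumerate}
\end{corollary}

In particular, the stable region cannot in general be cut out by finitely many $\beta$-invariants, nor by finitely many finite-dimensional families of them, as long as these are definable in an o-minimal structure. We stress two limitations: our varieties have large dimension, which we do not estimate, and our slices are curved rather than affine.

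The proof has three parts. We first bound the Mabuchi functional of a toric fibration from below by a linear functional of a convex function, plus the Mabuchi functionals of its torus quotients. The linear functional is of the type introduced by Donaldson \cite{Don}. Reductions of this kind are familiar for fibre bundles \cite{ACGT,AJL}, but we need degenerate fibres, which we describe in the language of Altmann-Hausen and Ilten-S\"u\ss{} \cite{AH,IS}. Second, we design a functional which vanishes on a non-constant even convex function precisely when an orbit of a matrix semigroup stays in a half-space. This uses the extremal norm of Rota-Strang \cite{RS} and a device of Turakainen \cite{Tur}, and is inspired by the undecidability theorem of Blondel-Tsitsiklis \cite{BT}. Third, we realise this functional exactly on a smooth variety. The key point is that the total scalar curvature of a surface is \emph{linear} in the K\"ahler class. Hence $(-1)$-curves and $(-3)$-curves on a scalar-flat surface contribute piecewise linear terms of opposite signs.

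\subsection*{Outline} Section \ref{sec:prelims} collects the results on K-stability that we use. Section \ref{sec:toric} treats toric fibrations, and Section \ref{sec:convex} constructs the functional. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and Corollary \ref{cor:intro} in Section \ref{sec:examples}.

\subsection*{Notation} Varieties are complex, and $\N$ contains $0$. We write $\|\cdot\|$ for the maximum norm. Inequalities between vectors are meant coordinatewise.

\section{Preliminaries}\label{sec:prelims}

\subsection{Coercivity and cscK metrics}
Let $X$ be a smooth projective variety of dimension $n$, let $\K$ be a compact group of automorphisms, and let $\alpha\in\Amp(X)$ be $\K$-invariant. Let $\mathcal M,\mathcal I,\mathcal J$ be the Mabuchi and Aubin functionals, normalised by the volume. Recall that $\mathcal J/n\le\mathcal I-\mathcal J\le n\mathcal J$. Set
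$$\sigma_\K(X,\alpha)=\sup\{c\ |\ \mathcal M-c(\mathcal I-\mathcal J)\text{ is bounded below on $\K$-invariant potentials}\}.$$
We omit $\K$ when it is trivial. The threshold is homogeneous of degree $-1$ in $\alpha$.

\begin{theorem}\label{thm:analytic}\leavevmode
\begin{enumerate}[(i)]
\item \cite{BJ3} The function $\alpha\mapsto\sigma_\K(X,\alpha)$ is continuous.
\item \cite{BDL} If $H^0(X,T_X)=0$ and $\alpha$ contains a cscK metric, then $\sigma(X,\alpha)>0$.
\item \cite{CC,BB} If $\sigma_\K(X,\alpha)>0$, then $\alpha$ contains a $\K$-invariant cscK metric. If $\sigma_\K(X,\alpha)\ge0$, then $\sigma(X,\alpha)\ge0$.
\end{enumerate}
\end{theorem}

The group causes no difficulty. The estimates of \cite{BJ3} compare the functionals of nearby classes on one and the same measure, so they restrict to invariant measures. In (iii), the solutions along Chen's continuity path with an invariant twisting form are unique, hence invariant. They minimise $\mathcal M+s(\mathcal I-\mathcal J)$, $s>0$, among all potentials.

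\subsection{K-stability}
We use the non-Archimedean formalism of \cite{BHJ,BJ1,BJ2}. A semiample test configuration $(\X,\L)$ for $(X,L)$, always compactified over $\pr^1$, defines a continuous potential $\phi$ on the Berkovich space of $X$. These potentials are dense in the finite energy space $\E^1(X,L)$. With $\mu=-K_X.L^{n-1}/L^n$, one has
$$\Mab(\phi)=\int A_X\MA(\phi)+\Ric(\phi)+n\mu\En(\phi),\qquad \J(\phi)=\sup\phi-\En(\phi).$$
If $\X$ dominates $X\times\pr^1$, then
$$\En(\phi)=\frac{\L^{n+1}}{(n+1)L^n},\qquad \Ric(\phi)=\frac{K_X.\L^n}{L^n}.$$
K-semistability means that $\Mab\ge0$ on test configurations. Uniform K-stability means that $\Mab\ge c\J$ on test configurations for some $c>0$. We need three facts.

\begin{enumerate}[(a)]
\item The log discrepancy $A_X$ is the supremum of the increasing net of piecewise linear functions $A_{\X'}$ attached to $K^{\log}_{\X'/\pr^1}-K_X$. Here $\X'$ runs over snc test configurations dominating $X\times\pr^1$ \cite{BJ2}. Let $\Mab_{\X'}$ be the functional obtained from $\Mab$ by replacing $A_X$ with $A_{\X'}$.
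\item The functionals $\En$, $\Ric$ and $\int g\MA(\cdot)$ are Lipschitz for the supremum norm, locally uniformly in $L$, whenever $g$ is piecewise linear or quasi-psh. This is the Chern-Levine-Nirenberg inequality \cite{BJ1}. It applies to $g(v)=-v(D)$ for an effective divisor $D$.
\item For $\phi\in\E^1(X,L)$, the psh envelopes of $\phi+sA_X$ are continuous and decrease to $\phi$ as $s\downarrow0$, and their entropies converge to that of $\phi$ \cite[Section 1.3]{DZ2}. Hence $\Mab$ and $\J$ converge too. A continuous psh potential is the uniform limit of the test configurations generated by its canonical filtration \cite{BJ1}. Both approximations preserve invariance under automorphisms.
\end{enumerate}

\begin{theorem}\label{thm:slope}\cite{Li22}, \cite[Theorem C]{BJ4}
Let $L$ be an ample $\Q$-line bundle. The slope of $\mathcal M$ along the geodesic ray attached to $\phi\in\E^1(X,L)$ is $\Mab(\phi)$. Every finite energy geodesic ray along which $\mathcal M$ has finite slope arises in this way.
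\end{theorem}

\begin{lemma}\label{lem:threshold}
Let $L$ be a $\K$-invariant ample $\Q$-line bundle and let $c\ge0$. Each of the following statements implies the next:
\begin{enumerate}[(i)]
\item $\sigma_\K(X,L)\ge nc$;
\item $\Mab\ge c\J$ on the $\K$-invariant elements of $\E^1(X,L)$;
\item $\sigma_\K(X,L)\ge c/n$.
\end{enumerate}
When $\K$ is trivial, (i) implies (ii) for real ample classes as well.
\end{lemma}

\begin{proof}
The first implication follows by taking slopes. It extends to real classes because $\sigma$ and the divisorial stability threshold are both continuous \cite[Theorem B]{BJ2}.

For the second we follow \cite{BBJ}. Suppose that $\mathcal M-c'\mathcal J$ is unbounded below on invariant potentials, for some $c'<c$. Take a sequence, with supremum zero, along which it tends to $-\infty$, and join each term to $0$ by a unit speed geodesic. By convexity of $\mathcal M$ and compactness of its sublevel sets in balls, these subconverge to an invariant ray along which $\mathcal M$ has slope at most $c'$. Theorem \ref{thm:slope} gives an invariant $\phi$ with $\J(\phi)=1$ and $\Mab(\phi)\le c'$, contradicting (ii).
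\end{proof}

\section{Toric fibrations and convex functions}\label{sec:toric}

\subsection{The construction}
Let $B$ be a normal projective variety of dimension $m$, and let $P\subset\R^k$ be a rational polytope of dimension $k$. Consider a family of $\R$-Cartier divisors
$$L_x=\Lambda+\sum_j\Psi_j(x)Z_j,\qquad x\in P,$$
where $\Lambda$ is a $\Q$-divisor, the $Z_j$ are prime divisors, and each $\Psi_j$ is a minimum of finitely many rational affine functions, called its \emph{pieces}. Define
$$\pi\colon X=\Proj_B\bigoplus_{e\ge0}\ \bigoplus_{\nu\in eP\cap\Z^k}\mathcal O_B(\lfloor eL_{\nu/e}\rfloor)\chi^\nu\longrightarrow B.$$
This is a normal variety of dimension $n=m+k$. It carries an action of $T=(\C^*)^k$ and a relatively ample tautological $\Q$-line bundle $L$. Its general fibre is the toric variety of $P$. Let $D$ be the closure of the toric boundary of the generic fibre. The components of $D$ are given by the same construction applied to the facets of $P$.

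Adding a fixed divisor $G$ to every $L_x$ replaces $L$ by $L+\pi^*G$. If $L_x$ is semiample for all rational $x$, then $L$ is semiample. It follows that $L$ is ample if every $L_x$ is ample. In that case, counting sections gives
\begin{equation}\label{eq:DH}
\frac{L^n}{n!}=\int_P\frac{L_x^m}{m!}dx,\qquad
\frac{\pi^*G.L^{n-1}}{(n-1)!}=\int_P\frac{G.L_x^{m-1}}{(m-1)!}dx,\qquad
\frac{D.L^{n-1}}{(n-1)!}=\int_{\partial P}\frac{L_x^m}{m!}d\sigma,
\end{equation}
where $d\sigma$ is the lattice measure. The second identity is the derivative of the first, and the third is the first applied to the facets. By continuity, all three hold when the $L_x$ are nef.

\begin{definition}
The data are \emph{regular} if $B$ is smooth, $\sum Z_j$ has simple normal crossings, all pieces have integral gradients, and the following holds. For every $b\in B$ and $x\in P$, list
\begin{itemize}
\item the primitive normals of the facets of $P$ through $x$;
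\item for each $Z_j\ni b$, the differences between the gradient of one piece of $\Psi_j$ active at $x$ and the gradients of the other active pieces.
\end{itemize}
This list must be part of a basis of $\Z^k$.
\end{definition}

\begin{lemma}\label{lem:regular}
For regular data, $X$ is smooth, $K_X+D=\pi^*K_B$, and
\begin{equation}\label{eq:discrepancy}
A_X(v)\ge v(D)+A_B(\pi(v))
\end{equation}
for every valuation $v$. If the constant terms of the pieces vary continuously through regular data, then $X$ is unchanged, and $L$ is an affine function of these constants.
\end{lemma}

\begin{proof}
Let $b\in B$ and $J=\{j\ |\ b\in Z_j\}$. Local equations of the $Z_j$ give a smooth map from a neighbourhood of $b$ to $\C^J$. Over this neighbourhood, $X$ is the pullback of the toric variety of
$$P_J=\{(x,y)\in P\times\R^J\ |\ y_j\ge-\Psi_j(x)\}.$$
Regularity says that $P_J$ is Delzant. So $X$ is smooth, and the normal fan of $P_J$ is locally constant in the constant terms. These terms are the coefficients of $L-\pi^*\Lambda$ along the vertical toric divisors. The normals of the corresponding facets have $y_j$-coordinate one, so each $\pi^*Z_j$ is reduced. This gives the formula for $K_X$.

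Suppose $v$ is divisorial. Choose a log smooth model of $B$ on which $\pi(v)$ is monomial, and let $\Omega$ generate its logarithmic top forms at the centre of $\pi(v)$. The form $\Omega\wedge d\log\chi_1\wedge\dots\wedge d\log\chi_k$ has at most a simple pole along $v$, which is \eqref{eq:discrepancy}. Any valuation is a limit of divisorial ones along which $A_X$ converges, so the general case follows from lower semicontinuity of $A_B$.
\end{proof}

We use the last assertion of the lemma to define $L$ when the constant terms are real. It is still ample if all $L_x$ are, being a convex combination of nearby rational classes of the same kind.

\subsection{Slicing test configurations}
Assume that the data are rational and regular, and that all $L_x$ are ample. Put
$$p(x)=\frac{L_x^m}{m!},\qquad q(x)=\frac{-K_B.L_x^{m-1}}{(m-1)!},\qquad \F(f)=\int_Pfq\,dx+\int_{\partial P}fp\,d\sigma.$$
We also assume that $\F(1)=0$. By \eqref{eq:DH}, this means that $K_X.L^{n-1}=0$.

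\begin{proposition}\label{prop:slice}
Every continuous $T$-invariant $\phi\in\E^1(X,L)$ determines continuous potentials $\phi_x\in\E^1(B,L_x)$ such that $f(x)=-\sup\phi_x$ is continuous and convex, and
\begin{align}
\frac{L^n}{n!}\Mab(\phi)&\ge\F(f)+\int_P\big(p\Mab(\phi_x)+q\J(\phi_x)\big)dx,\label{eq:M}\\
\frac{L^n}{n!}\J(\phi)&=\int_P\big(f-\min f+\J(\phi_x)\big)p\,dx.\label{eq:J}
\end{align}
Every rational piecewise linear convex function $f$ arises from a test configuration for which the $\phi_x$ are constant and \eqref{eq:M} is an equality.
\end{proposition}

\begin{proof}
\emph{Test configurations.} Suppose first that $\phi$ comes from a normal $T$-equivariant test configuration $(\X,\L)$. After adding a constant, we may assume that $\L$ is ample. For rational $x$ and sufficiently divisible $e$, the weight $ex$ part of $H^0(\X,e\L)$ is a linear system on $B\times\pr^1$. It restricts to $|eL_x|$ on each non-central fibre. Let $e\L_x$ be its moving part.

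Apply the structure theorem of Altmann-Hausen \cite[Theorem 3.4]{AH} to the normal, finitely generated section ring of $\L$. It shows that $x\mapsto\L_x$ is a concave piecewise linear family of semiample divisors, from which the ring is recovered. Blowing up finitely many base ideals, we realise all $\L_x$ on one test configuration $\B$ for $B$. Up to pullback, $(\X,\L)$ is then given by the construction above applied to $(\B,\L_x)$.

Let $\phi_x$ be the potential of $(\B,\L_x)$. Its supremum is the coefficient of $\L_x-L_x$ along the strict transform of $B\times\{0\}$, so $f$ is convex. The supremum of a potential is also the largest normalised weight of its filtration, so $\sup\phi=-\min f$. The first identity of \eqref{eq:DH} for $\X$ reads
$$\frac{L^n}{n!}\En(\phi)=\int_Pp\En(\phi_x)dx,$$
and \eqref{eq:J} follows.

Fix an snc test configuration $\B'$ dominating $B\times\pr^1$, and set
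$$\Mab'(\phi)=\int\big(v(D)+A_{\B'}(\pi(v))\big)\MA(\phi)+\Ric(\phi).$$
By \eqref{eq:discrepancy} we have $\Mab'\le\Mab$ on all continuous potentials. We may assume that $\B$ dominates $\B'$. Let $\D\subset\X$ be the closure of $D\times\C^*$. Since $K_X+D=\pi^*K_B$,
$$L^n\Mab'(\phi)=\big(\pi^*K^{\log}_{\B'/\pr^1}-\D\big).\L^n.$$
The average scalar curvature of $(B,L_x)$ is $q/p$. So the other two identities of \eqref{eq:DH} give
\begin{equation}\label{eq:truncated}
\frac{L^n}{n!}\Mab'(\phi)=\int_P\big(p\Mab_{\B'}(\phi_x)-q\En(\phi_x)\big)dx-\int_{\partial P}p\En(\phi_x)d\sigma.
\end{equation}

\emph{Continuous potentials.} The map $\phi\mapsto\phi_x$ is monotone and commutes with adding constants. It is therefore $1$-Lipschitz for the supremum norm, and by (c) it extends to continuous invariant potentials. By (b), the identities \eqref{eq:J} and \eqref{eq:truncated} persist, with integrands continuous in $x$. Now take the supremum over $\B'$. Monotone convergence holds for increasing nets of continuous functions, so (a) lets us replace $\Mab_{\B'}$ by $\Mab$ under the integral. Substituting $\En(\phi_x)=-f(x)-\J(\phi_x)$ and discarding $\int_{\partial P}p\J(\phi_x)d\sigma\ge0$ gives \eqref{eq:M}.

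\emph{The case of equality.} Given $f$, take $\B=B\times\pr^1$ and $\L_x=L_x-f(x)(B\times\{0\})$. The components of $\X_0$ correspond to the domains of linearity of $f$. Their valuations are trivial on $B$ and toric on the generic fibre, so they give equality in \eqref{eq:discrepancy}. Thus $\Mab(\phi)=\Mab'(\phi)$, and the right side of \eqref{eq:truncated} equals $\F(f)$.
\end{proof}

\section{From effectively open sets to convex functions}\label{sec:convex}

Fix an effectively open set $U\subset[0,1]^d$. All choices in this section are rational and independent of $\theta$, unless indicated otherwise.

\subsection{Passing to a matrix semigroup}
For a possibly empty word $\mathbf i=(i_1,\dots,i_l)$, write $A_{\mathbf i}=A_{i_l}\cdots A_{i_1}$. Let $\mathbf 1=(1,\dots,1)$.

\begin{lemma}\label{lem:matrices}
There are integers $h,b\ge2$, finitely many $h\times h$ matrices $A_i$, a linear form $\ell$, and an injective polynomial map $\theta\mapsto u_\theta$ from $[0,1]^d$ to $\Delta=[\frac12,\frac32]^h$, with the following properties. The entries of $bA_i$ and the coefficients of $\ell$ are positive integers, and $A_i\mathbf 1=\mathbf 1$. With $\lambda=\ell(\mathbf 1)$,
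$$\theta\in U\iff \ell(A_{\mathbf i}u_\theta)>\lambda\text{ for some word }\mathbf i.$$
\end{lemma}

\begin{proof}
Consider the pairs $(a,c)\in\N^d\times\N_{>0}$ for which the ball $\{\sum_j(c\theta_j-a_j)^2<d\}$ lies in one of the balls defining $U$. They form a recursively enumerable set, and the corresponding balls cover $U$. By the Davis-Putnam-Robinson-Matiyasevich theorem \cite{Dav}, this set is the projection of the zero set in $\N^r$ of an integer polynomial $F(a,c,z)$. Hence $\theta\in U$ if and only if
$$F_\theta=d-\sum_j(c\theta_j-a_j)^2-dF^2$$
is positive at some point of $\N^r$.

Identify the polynomials in $r$ variables of degree at most $\max_\theta\deg F_\theta$ with $\R^{h/2}$, listing the constant term first. Let $N_i$ be the integer matrix which shifts the $i$th variable by one. For a large integer $c_0$, put $b=c_0h$ and
$$bA_i=\begin{pmatrix}N_i&-N_i\\-N_i&N_i\end{pmatrix}+c_0\mathbf 1\mathbf 1^{\mathsf T},\qquad u_\theta=\mathbf 1+\delta(F_\theta,-F_\theta),\qquad \ell(u)=u_1+\sum_ju_j,$$
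with $\delta>0$ small. If the letter $i$ occurs $n_i$ times in a word $\mathbf i$ of length $l$, then
$$\ell(A_{\mathbf i}u_\theta)=\lambda+\delta(2/b)^lF_\theta(n_1,\dots,n_r).$$
Finally, the coefficient of $ca_j$ in $F_\theta$ determines $\theta_j$.
\end{proof}

Note that $A_i\Delta\subset\Delta$. Write $|u|$ for the vector of absolute values of $u$, and define
$$G(u)=\sup_{\mathbf i}\ell(A_{\mathbf i}|u|).$$
This is a norm which is monotone in $|u|$. It satisfies
\begin{equation}\label{eq:G}
\ell(|u|)\le G(u)\le\lambda\|u\|,\qquad G(A_iu)\le G(u),\qquad \theta\notin U\iff G(u_\theta)\le\lambda.
\end{equation}

Put $k=2h+1$. Write $x=(u,v,t)\in\R^h\times\R^h\times\R$ and $y=(u,v)$. Our model is the even convex function
$$f_*(x)=\max\{G(u),\ G(v/b),\ |t|,\ 2\lambda(\|y\|-2b)\}.$$
Let $\alpha_0=t$, and let $\alpha_j=2\lambda(y_j-2b)$ for $1\le j\le2h$. Define convex polyhedra
$$C_j=\big\{x\ |\ \alpha_j(x)\ge\max\{\lambda\|y\|,\ |t|,\ 2\lambda(\|y\|-2b)\}\big\},\qquad 0\le j\le2h.$$
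Then $f_*=\alpha_j$ on $C_j$. The polyhedra $\pm C_j$ have disjoint non-empty interiors, and they cover the complement of a bounded set.

\subsection{Windows}
A \emph{shear} is a map $\Sigma(u,v,t)=(u,v-Mu,t-\ell'(u))$, where the matrix $M$ and the linear form $\ell'$ are integral.

\begin{definition}
A \emph{window} $W=(Q,\Xi)$ consists of an open sheared cube $Q=\{\|\Sigma(x-z)\|<r\}$ and a finite set $\Xi\subset\R^k$ with sum zero. Its \emph{direction} is the span $V$ of $\Xi$, and its \emph{reach} is $\hat Q=\overline Q+\conv\Xi$. A convex function $f$ \emph{fits} $W$ if
$$\sum_{\xi\in\Xi}\big(f(x+\xi)-f(x)\big)=0\quad\text{for all }x\in Q.$$
\end{definition}

\begin{lemma}\label{lem:fit}
Let $f$ be convex on an open convex set containing $\hat Q$, and suppose that $f$ fits $W$. Then there is a linear form $s$ on $V$, the \emph{slope} of $f$ on $W$, such that
$$f(x+\xi)\ge f(x)+s(\xi)\qquad\text{for }x\in\hat Q,\ \xi\in V,$$
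whenever the left side is defined. In particular, if $V=\R^k$ then $f$ is affine on $\hat Q$.
\end{lemma}

\begin{proof}
Equality in Jensen's inequality shows that $f$ is affine on $x+\conv\Xi$ for each $x\in Q$. This set is a neighbourhood of $x$ in $x+V$, so $\partial_\xi^2f=0$ on $Q$ for $\xi\in V$. The distributional Hessian of $f$ is positive semidefinite, so $\partial_\xi\nabla f=0$. Thus $\partial_\xi f$ is a constant $s(\xi)$ on $Q$. For $x\in Q$, the restriction of $f$ to $x+V$ has subgradient $s$ at every point of $x+\conv\Xi$. The inequality extends to $\hat Q$ by continuity.
\end{proof}

We now choose a finite collection $\mathcal W_\theta$ of windows. Fix a small $r>0$ with $1/r\in\N$, and a finite set of points $u'\in\Delta$ such that the cubes $\|u-u'\|\le r/2$ cover $\Delta$. For every $u'$ and $i$, take the following windows.

\begin{enumerate}[(I)]
\item The set $\Xi$ is $\{\pm r\}^h$ in the $v$-coordinates, and
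$$Q=\{\|u-u'\|<r,\quad -3r\mathbf 1<v-bA_iu<-r\mathbf 1,\quad |t-\lambda|<r\}.$$
\item The set $\Xi$ is $\{\pm r/b\}^h$ in the $u$-coordinates, and
$$Q=\{\|u-u'\|<r,\quad r\mathbf 1<v-bu<3r\mathbf 1,\quad |t-\lambda|<r\}.$$
\item The set $\Xi$ is $\{\pm r\}$ in the $t$-coordinate, and
$$Q=\{\|u-u'\|<r,\quad \|v-bu\|<r,\quad -3r<t-\ell(u)<-r\}.$$
\end{enumerate}

Since $r$ is small, all coordinates are positive and $\|y\|<2b$ on the reaches. On the three types of reach we have, respectively, $v\le bA_iu$, $bu\le v$ and $t\le\ell(u)$. By \eqref{eq:G}, $f_*$ is independent of $v$, $u$ and $t$ on them, respectively. So $f_*$ fits these windows. Moreover, for every $u\in\Delta$, the points
\begin{equation}\label{eq:reach}
(u,bA_iu,\lambda),\qquad (u,bu,\lambda),\qquad (u,bu,\ell(u))
\end{equation}
lie in reaches of types (I), (II) and (III), respectively.

\begin{enumerate}[(I)]\setcounter{enumi}{3}
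\item For $0\le j\le2h$, take a window $W_j=(Q_j,\Xi_j)$ with centre $z_j$ and direction $\R^k$, whose reach lies in the interior of $C_j$. We require the interior of $z_0+\conv\Xi_0$ to contain $\{(u,bu,2b\lambda)\ |\ u\in\Delta\}$, which is a compact subset of the interior of $C_0$.

Fix a closed cube $\Pi_j$ centred at $z_j$ in the interior of $z_j+\conv\Xi_j$. Take $Q_j$ so small that
\begin{equation}\label{eq:small}
\Pi_j\subset x+\conv\Xi_j\ \text{ for }x\in Q_j,\qquad Q_j-z_j\subset\frac{\Pi_j-z_j}{2|\Xi_j|}.
\end{equation}

\item Add finite chains of windows, each chain having a common direction and overlapping consecutive cubes $Q$, which join
\begin{itemize}
\item each cube of type (I) to $z_0$, with direction the $v$-space;
\item each cube of type (II) to $z_0$, with direction the $u$-space;
\item each cube of type (III) to all points $\pm z_j$, $j\ge1$, with direction the $t$-axis.
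\end{itemize}
These can be chosen so that $f_*$ fits them. Indeed, a cube of type (I) lies in the open set $\{G(v/b)<G(u),\ \|y\|<2b\}$, on which $f_*$ is independent of $v$. Increasing $t$ moves a point within this set into the interior of $C_0$, where $f_*=t$. So we may cover a path to $z_0$ by small windows. Type (II) is treated in the same way. For type (III), use the connected open set $\{|t|<f_*\}$, on which $f_*$ is locally independent of $t$.

\item Take the unsheared window of radius $r$ with $\Xi=\{\pm r\}^k$ and reach
$$(u_\theta,bu_\theta,\lambda)+[-4r,0]^{2h}\times[0,4r].$$
Take also its translates in the $t$-direction by $r,2r,\dots,(2b-1)\lambda$.
\end{enumerate}

Only the windows of type (VI) depend on $\theta$, and they do so by translation.

\begin{lemma}\label{lem:dichotomy}\leavevmode
\begin{enumerate}[(i)]
\item If $\theta\notin U$, then $f_*$ fits every window of $\mathcal W_\theta$.
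\item Let $\theta\in U$, and let $f$ be an even convex function fitting every window of $\mathcal W_\theta$. Let $a_j$ be the affine function which equals $f$ near $z_j$. Then $\partial_ta_0\le0$, and $\partial_ta_j=0$ for $j\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Only type (VI) remains to be checked. On these reaches, $G(u)$ and $G(v/b)$ are at most $G(u_\theta)\le\lambda\le t$. So $f_*=t$ there.

(ii) Slopes are constant along a chain. Hence the slope of $f$ on a window of type (III) equals $\partial_ta_j$ for each $j\ge1$. By evenness it also equals $-\partial_ta_j$, so it is zero. Similarly, the function $g=f-a_0\ge0$ has slope zero on the windows of types (I) and (II). Lemma \ref{lem:fit} and \eqref{eq:reach} give, for $u\in\Delta$,
$$g(u,bu,\lambda)\ge g(u,bA_iu,\lambda)\ge g(A_iu,bA_iu,\lambda).$$

The function $f$ is affine on the column formed by the reaches of type (VI). This column meets $z_0+\conv\Xi_0$ in a set with non-empty interior. Therefore $g(u_\theta,bu_\theta,\lambda)=0$. By induction, $g(u,bu,\lambda)=0$ for every $u=A_{\mathbf i}u_\theta$.

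Choose the word $\mathbf i$ so that $\ell(u)>\lambda$. Applying Lemma \ref{lem:fit} to a window of type (III), we obtain
$$a_0(u,bu,\lambda)=f(u,bu,\lambda)\ge f(u,bu,\ell(u))\ge a_0(u,bu,\ell(u)).$$
Thus $\partial_ta_0\le0$.
\end{proof}

\subsection{The functional}\label{sec:functional}
Call the convex function
$$\epsilon_{\Sigma,z,c}(x)=\max\{c,\|\Sigma(x-z)\|\},\qquad c>0,$$
\emph{elementary}, and call $c$ its \emph{floor}. We omit $\Sigma$ when it is the identity. For a window $W$, the function $\psi_W=\epsilon_{\Sigma,z,r}-\epsilon_{\Sigma,z,r/2}$ is non-negative, and is positive exactly on $Q$. Put $w_W=\sum_{\xi\in\Xi}(\psi_W(\cdot-\xi)-\psi_W)$. For convex $f$,
$$W(f):=\int fw_W\,dx=\int\psi_W(x)\sum_{\xi\in\Xi}\big(f(x+\xi)-f(x)\big)dx\ge0,$$
with equality if and only if $f$ fits $W$. If $g\ge0$ is convex and $g(z_j)=0$, then \eqref{eq:small} gives
\begin{equation}\label{eq:control}
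W_j(g)\ge\frac12\Big(\int\psi_{W_j}dx\Big)\max_{\Pi_j}g.
\end{equation}

We also need small terms which absorb a boundary measure. For $|s|<\delta$, put
$$\omega_{z,s}=\sum_{i=0}^k(-1)^{k-i}\binom ki\big(\epsilon_{z,(i+2)\delta+s}-\epsilon_{z,(i+2)\delta}\big).$$
This function is symmetric about $z$, is supported within distance $(k+3)\delta$ of $z$, and is bounded by $2^k|s|$. Since $\int(\epsilon_{z,c'}-\epsilon_{z,c})dx=\int_c^{c'}(2a)^kda$, its integral is $2^kk!\delta^ks$.

Fix $\delta$ small, and sum such terms over $k+1$ affinely independent interior points of $\Pi_j$. This gives functions $\omega_j$ supported in $\Pi_j$, depending on a small parameter $s_j\in\R^{k+1}$. The map $s_j\mapsto\int(1,x)\omega_j\,dx$ is the restriction of a linear isomorphism defined over $\Q$.

Set
$$w^+=\sum_{W\in\mathcal W_\theta}w_W+\sum_j\omega_j,\qquad w(x)=w^+(x)+w^+(-x).$$
Listing terms with repetition, we can write
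\begin{equation}\label{eq:w}
w=\sum_{0<|a|\le N}k_a\epsilon_a,\qquad k_{-a}=k_a\in\{\pm1\},\qquad \epsilon_{-a}(x)=\epsilon_a(-x),
\end{equation}
with each $\epsilon_a$ elementary. The number $N$, the signs and the shears are fixed. The centres are affine functions of $u_\theta$, and the floors are affine functions of the $s_j$.

Let $P=\prod_{i=1}^k[-R_i,R_i]$, with coordinates ordered as $(u,v,t)$, where $R_1$ and all ratios $R_{i+1}/R_i$ are large integers. We may assume that all reaches, and all sets on which some $\epsilon_a$ equals its floor, lie in $P$ at distance more than $1$ from $\partial P$. We may also assume that the $\pm C_j$ cover $\partial P$, and that the facet $\{t=R_k\}$ lies in $C_0$. Note that $\epsilon_a|_{\partial P}$ does not depend on the $s_j$.

\begin{proposition}\label{prop:functional}
There is a $\delta_0>0$ with the following property. Let $\varrho_\theta$ be even functions on $\partial P$, jointly continuous in $(\theta,x)$, with $0<\varrho_\theta<\delta_0$. Determine $s_j=s_j(\theta)$ by
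\begin{equation}\label{eq:balance}
\int(1,x)\,\omega_j\,dx=-\int_{C_j\cap\partial P}(1,x)\,\varrho_\theta\,d\sigma.
\end{equation}
Then the functional
$$\F_\theta(f)=\int_Pfw\,dx+\int_{\partial P}f\varrho_\theta\,d\sigma$$
vanishes on affine functions and is non-negative on continuous convex functions. Moreover:
\begin{enumerate}[(i)]
\item if $\theta\notin U$, then $\F_\theta(f_*)=0$;
\item if $\theta_0\in U$, there is a $c>0$ such that $\F_\theta(f)\ge c\int_P(f-f(0))dx$ for all $\theta$ near $\theta_0$ and all continuous even convex $f$.
\end{enumerate}
\end{proposition}

\begin{proof}
The functional vanishes on odd functions, so we may take $f$ even. Let $a_j$ be a supporting affine function of $f$ at $z_j$, and put $g_j=f-a_j\ge0$. By \eqref{eq:balance},
$$\frac12\F_\theta(f)=\sum_WW(f)+\sum_j\Big(\int g_j\omega_j\,dx+\int_{C_j\cap\partial P}g_j\varrho_\theta\,d\sigma\Big).$$
This vanishes for constant $f$. It also proves (i), by Lemma \ref{lem:dichotomy}(i) and because $f_*$ is affine on each $C_j$. If $\delta_0$ is small then so are the $s_j$, and \eqref{eq:control} gives $|\int g_j\omega_j\,dx|\le\frac12W_j(f)$. Hence
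\begin{equation}\label{eq:lower}
\F_\theta(f)\ge\sum_WW(f)+2\sum_j\int_{C_j\cap\partial P}g_j\varrho_\theta\,d\sigma\ge0.
\end{equation}

For (ii) we use a compactness argument, as in \cite{Don}. Normalise $f(0)=0$. Then $f\ge0$ and $\int_Pf\,dx\le C\int_{\partial P}f\,d\sigma$. If (ii) fails, there are $\theta_l\to\theta_0$ and normalised even convex functions $f_l$ with
$$\int_{\partial P}f_l\,d\sigma=1,\qquad \F_{\theta_l}(f_l)\to0.$$
After passing to a subsequence, $f_l\to f$ locally uniformly in the interior of $P$, and the supporting functions $a_{j,l}$ converge to supporting functions $a_j$ of $f$. By \eqref{eq:lower}, $f$ fits every window of $\mathcal W_{\theta_0}$, and
\begin{equation}\label{eq:boundary}
\int_{C_j\cap\partial P}(f_l-a_{j,l})d\sigma\to0.
\end{equation}

We have $f_l(x)\ge\max\{0,a_{0,l}(x),a_{j,l}(\pm x)\}$. So \eqref{eq:boundary} with index $0$ shows that $a_0\ge0$ and $a_0(x)\ge a_j(\pm x)$ on the facet $\{t=R_k\}$. For $j\ge1$, Lemma \ref{lem:dichotomy}(ii) extends these inequalities to all of $P$.

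On the other hand, $a_j(\pm x)=f(x)\ge a_0(x)$ near $\pm z_j$. Thus $a_0(x)=a_j(x)=a_j(-x)$ identically, and all the $a_j$ equal a single constant. This constant is non-negative and at most $f(0)=0$, so it is zero. Now \eqref{eq:boundary} and evenness give $\int_{\partial P}f_l\,d\sigma\to0$, a contradiction.
\end{proof}

\section{Effectively open sets and the cscK cone}\label{sec:proof}

Here we prove Theorem \ref{thm:main}. In the first two subsections we keep the data of Section \ref{sec:convex}.

\subsection{Building the variety}

\begin{lemma}\label{lem:surface}
There is a smooth projective surface $S$ over $\overline\Q$, with $H^0(S,T_S)=0$, carrying
\begin{enumerate}[(i)]
\item a free involution $\iota$;
\item disjoint smooth curves $Z_a$, $0<|a|\le N$, with $K_S.Z_a=k_a$ and $\iota(Z_a)=Z_{-a}$;
\item an $\iota$-invariant ample divisor $H$, with $K_S.H=0$, whose class contains a cscK metric.
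\end{enumerate}
\end{lemma}

\begin{proof}
Take a connected \'etale double cover $C\to\bar C$ of a curve of genus two. Let $E$ be a stable bundle of rank two and degree zero on $\bar C$ whose pullback to $C$ is stable. This is a non-empty Zariski open condition, so we may work over $\overline\Q$. By the Narasimhan-Seshadri theorem, $\pr(E)$ has a scalar-flat K\"ahler metric which is locally a product. Neither $\pr(E)$ nor its pullback to $C$ has vector fields.

We use the following theorem \cite{KLP,AP}: if a compact scalar-flat K\"ahler surface has $c_1\ne0$ in real cohomology and has no vector fields, then its blow-up at any finite set is scalar-flat K\"ahler. Blow up $N$ points of $\pr(E)$. Then, whenever $k_a=1$, blow up two points of the $a$th exceptional curve. The resulting scalar-flat surface $\bar S$ contains disjoint $(-1)$-curves and $(-3)$-curves of canonical degrees $k_1,\dots,k_N$.

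The cscK cone of $\bar S$ is open and $h^{2,0}(\bar S)=0$. So this cone contains a rational class orthogonal to $K_{\bar S}$. Take $S=\bar S\times_{\bar C}C$, on which each of the rational curves splits into two.
\end{proof}

Let $\mathcal N$ be a compact neighbourhood of $H$ in the cscK cone of $S$. For a large integer $\kappa$, put
$$H_x=\kappa H-\sum_a\epsilon_a(x)Z_a.$$
The $\epsilon_a$ are bounded on $P$, uniformly in all parameters. Hence $H_x\in\kappa\mathcal N$ for $\kappa\gg0$. By \eqref{eq:w}, we have $-K_S.H_x=w(x)$.

Choose a smooth curve $\Gamma\in|\kappa H|$. For rational $0<\eta<1/k$, put
$$\Psi_0(x)=\min\{1,\ i\eta+R_i\pm x_i\ (1\le i\le k)\}.$$
On $B=S\times S$, consider the family of ample divisors
\begin{equation}\label{eq:family}
L_x=\mathrm{pr}_1^*H_x+\Psi_0(x)\,\mathrm{pr}_2^*\Gamma.
\end{equation}
We have $K_S.\Gamma=0$, and $\Psi_0=1$ on the support of $w$. Therefore
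\begin{equation}\label{eq:pq}
p=\frac{\Gamma^2}2\cdot\frac{\Psi_0^2H_x^2}2,\qquad q=\frac{\Gamma^2}2\,w.
\end{equation}

We fix the remaining parameters in the following order.

\emph{The choice of $\kappa$.} Products of cscK metrics are cscK. So, by Theorem \ref{thm:analytic}, $\sigma(B,\cdot)$ has a positive lower bound on $\mathrm{pr}_1^*\mathcal N+\mathrm{pr}_2^*H$. On the support of $w$ we thus have $\sigma(B,L_x)\ge c/\kappa$, whereas $q/p=2w/H_x^2=O(\kappa^{-2})$. Choose $\kappa$ so that $\sigma(B,L_x)\ge8|q/p|$ there. This choice does not depend on $\eta$.

\emph{The choice of $\eta$ and $s_j$.} On $\partial P$ we have $0<\Psi_0\le k\eta$. The function $\varrho_\theta=\frac12\Psi_0^2H_x^2$ on $\partial P$ is even and does not depend on the $s_j$. Choose $\eta$ so that $\varrho_\theta<\delta_0$, and then define $s_j(\theta)$ by \eqref{eq:balance}. By \eqref{eq:pq}, the functional of Section \ref{sec:toric} is now exactly
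\begin{equation}\label{eq:exact}
\F=\tfrac12\Gamma^2\,\F_\theta.
\end{equation}

All the $L_x$ lie in a compact subset of the cscK cone of the fourfold $B$. So Lemma \ref{lem:threshold} and the choice of $\kappa$ give a constant $c_1>0$ such that, for all $x$ and $\theta$,
\begin{equation}\label{eq:base}
p\Mab+q\J\ge c_1p\J\qquad\text{on }\E^1(B,L_x).
\end{equation}

\begin{lemma}
The data \eqref{eq:family} are regular for every $\theta$.
\end{lemma}

\begin{proof}
The curves $Z_a$ are disjoint. So at a point of $B$ we need only consider $\Psi_0$ and one function $\epsilon=\epsilon_{\Sigma,z,c}$. Fix $x\in P$, and let $I=\{i\ |\ |x_i|\ge R_i-1\}$. We identify gradients with linear forms.

Every facet through $x$, and every non-constant piece of $\Psi_0$ active at $x$, has index in $I$. If the piece of index $i$ is active and $x$ lies on the corresponding facet, then $\Psi_0(x)=i\eta$. This happens for at most one $i$, and never when the constant piece is active. Hence the vectors contributed by $\partial P$ and $\Psi_0$ are part of a basis of $\bigoplus_{i\in I}\Z x_i$. It suffices to show that the differences contributed by $\epsilon$, together with the $x_i$ for $i\in I$, are part of a basis of $\Z^k$.

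Let $\Sigma_i$ be the coordinates of $\Sigma$, and let $I'=\{i\ |\ |\Sigma_i(x-z)|=\epsilon(x)\}$. As $c>0$, only one sign is active for each $i\in I'$. The forms $\Sigma_i$ for $i\in I'$, together with the $x_i$ for $i\notin I'$, are a basis of $\Z^k$. This settles the case $I\cap I'=\emptyset$.

Suppose that $I\cap I'\neq\emptyset$. For $i\in I$ we have $R_i/2\le|\Sigma_i(x-z)|\le2R_i$. So the floor is not active, and $I\cap I'=\{i_*\}$ with $i_*=\max I$. In the basis above, replace each $\Sigma_i$, $i\in I'\setminus\{i_*\}$, by its signed difference with $\Sigma_{i_*}$. It remains to replace $\Sigma_{i_*}$ by $x_{i_*}$. If $i_*\le h$, these forms are equal. If $i_*>h$, then $\epsilon(x)\ge R_{i_*}/2>2R_h$, so $I'$ contains no index at most $h$. The basis then contains $x_1,\dots,x_h$, and $\Sigma_{i_*}-x_{i_*}$ is an integral combination of them.
\end{proof}

By Lemma \ref{lem:regular}, we obtain one smooth variety $X$ over $\overline\Q$, with ample classes $L_\theta$. Let $\iota$ act on the first factor of $B$. Since $\iota^*L_x=L_{-x}$, it lifts to a free involution of $X$ which inverts $T$ and preserves each $L_\theta$. Put
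$$Y=X/\iota,\qquad \K=(S^1)^k\rtimes\langle\iota\rangle,$$
and write $L_\theta$ also for the induced class on $Y$.

\begin{lemma}
We have $H^0(Y,T_Y)=0$. The map $\theta\mapsto L_\theta$ is continuous, injective and $\Q$-semialgebraic, and it sends rational points to rational classes.
\end{lemma}

\begin{proof}
Since $\pi_*\mathcal O_X=\mathcal O_B$ and $H^0(B,T_B)=0$, every vector field on $X$ is vertical. The general fibre is $(\pr^1)^k$. Let $\zeta_i=\chi_i\partial/\partial\chi_i$. These fields frame the relative tangent bundle at the generic point of each vertical divisor. So the vector fields of $T$-weight zero form $\mathrm{Lie}\,T$.

A field of non-zero weight has the form $g\chi_i^{\mp1}\zeta_i$, where $g\in\C(B)$ is regular away from the divisors $Z_a\times S$ and $S\times\Gamma$. Along the divisor given by the piece $i\eta+R_i\pm x_i$, the field has order $\mathrm{ord}_{S\times\Gamma}(g)-1$. Thus $g$ is regular on a general surface $\{b\}\times S$ and vanishes along $\Gamma$, which forces $g=0$. Hence $H^0(X,T_X)=\mathrm{Lie}\,T$. As $\iota$ acts on this space by $-1$, the first claim follows.

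The right side of \eqref{eq:balance} is a sum of integrals of polynomials over polytopes whose facets move affinely with $u_\theta$. It is therefore a continuous piecewise polynomial function of $u_\theta$, with rational data. By Lemma \ref{lem:regular}, so is $L_\theta$. Finally, the degrees of $L_\theta$ on the toric curves over a general point of $Z_a\times S$ determine $\epsilon_a$ up to an additive constant. They therefore determine its centre, hence $u_\theta$, and hence $\theta$.
\end{proof}

\subsection{The stable classes}

\begin{proof}[Proof of Theorem \ref{thm:main}, (i) implies (ii)]
Since $\F_\theta(1)=0$, we have $K_X.L_\theta^{n-1}=0$. So any cscK metric in $L_\theta$ is scalar-flat, and Proposition \ref{prop:slice} applies when $\theta$ is rational. If $\phi$ is $\K$-invariant, then $\phi_{-x}=\iota^*\phi_x$. The associated function $f$ is then even, and $\min f=f(0)$.

Suppose that $\theta_0\in U$. Combine \eqref{eq:M}, \eqref{eq:J}, \eqref{eq:exact} and \eqref{eq:base} with Proposition \ref{prop:functional}(ii). This gives a $c>0$ such that, for all rational $\theta$ near $\theta_0$, we have $\Mab\ge c\J$ on continuous $\K$-invariant potentials for $L_\theta$. By fact (c) of Section \ref{sec:prelims}, the same holds on all $\K$-invariant potentials of finite energy. Lemma \ref{lem:threshold} gives $\sigma_\K(X,L_\theta)\ge c/n$, and by continuity $\sigma_\K(X,L_{\theta_0})>0$. So $L_{\theta_0}$ contains a $\K$-invariant cscK metric, which descends to $Y$.

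Suppose that $\theta_0\notin U$. Choose rational $\theta_l\to\theta_0$, and even rational piecewise linear convex functions $f_l$ converging uniformly to $f_*$. Let $\phi_l$ be the corresponding $\K$-invariant test configurations for $(X,L_{\theta_l})$. By Propositions \ref{prop:slice} and \ref{prop:functional}(i), we have $\Mab(\phi_l)\to0$. As $f_*$ is not constant, $\J(\phi_l)$ has a positive limit. Lemma \ref{lem:threshold} and continuity give $\sigma_\K(X,L_{\theta_0})\le0$. Since $\K$-invariant potentials descend to $Y$, also $\sigma(Y,L_{\theta_0})\le0$. By Theorem \ref{thm:analytic}(ii), the class $L_{\theta_0}$ on $Y$ contains no cscK metric.

Finally, let $\theta$ be rational. The first argument, with $c=0$, shows that $\sigma_\K(X,L_\theta)\ge0$. Hence $\sigma(Y,L_\theta)\ge\sigma(X,L_\theta)\ge0$, and $(Y,L_\theta)$ is K-semistable. If $\theta\in U$, it is uniformly K-stable by Theorem \ref{thm:analytic}(ii) and Lemma \ref{lem:threshold}. If $\theta\notin U$, take $\theta_l=\theta$ above. The test configurations $\phi_l$ descend to $Y$ and violate uniform K-stability.
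\end{proof}

\subsection{The converse}

\begin{proposition}\label{prop:converse}
Let $Y$ be a smooth projective variety over $\overline\Q$ with $H^0(Y,T_Y)=0$. Then its cscK cone is the union of a recursively enumerable family of rational open balls.
\end{proposition}

\begin{proof}
We show that every cscK metric has a finite certificate, in the form of an approximate solution. Fix a basis of $N^1(Y)_\R$ consisting of very ample classes, with Fubini-Study forms $\omega_i$ defined over $\overline\Q$. Let $z_a$ be homogeneous coordinates for the first embedding. Let $\mathcal P$ be the set of real-valued polynomials in the functions $z_a\bar z_b/|z|^2$ with coefficients in $\Q(\sqrt{-1})$. It is countable, and dense in $C^\infty(Y)$.

Fix a large integer $s$, write $\|\cdot\|_s$ for the $H^s$-norm of $\omega_1$, and let $dV$ be the volume form of $\omega_1$. Consider
$$\Phi(a,\psi)=\Scal\Big(\sum a_i\omega_i+dd^c\psi\Big)-\int_Y\psi\,dV\in H^s,\qquad\psi\in H^{s+4},$$
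defined where the form is positive. By elliptic regularity, the class with coordinates $a$ contains a cscK metric if and only if $\Phi(a,\cdot)$ has a zero. The linearisation $\mathsf D$ of $\Phi$ in $\psi$ is an elliptic operator plus a term of rank one, and has index zero. At a zero of $\Phi$ it is invertible, because the kernel of the Lichnerowicz operator consists of constants.

Let $a$ be rational and let $\psi\in\mathcal P$. Norms and integrals of the resulting explicit functions can be computed to any precision. Given bounds for the metric, its inverse and finitely many derivatives, the usual proof of the elliptic estimate computes a constant $C$ with
$$\|\phi\|_{s+4}\le C\big(\|\mathsf D\phi\|_s+\|\phi\|_0\big).$$
The same bounds control the first two derivatives of $\Phi$ on an explicit ball about $(a,\psi)$.

The $C^1$-norm is controlled by $\|\cdot\|_{s+4}$. So, taking peak functions $h_j\in\mathcal P$ concentrated at the points of a sufficiently fine net, we can compute a constant $C'$ with
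$$\|\phi\|_{s+4}\le C'\Big(\|\mathsf D\phi\|_s+\sum_j|\langle\phi,h_j\rangle|\Big).$$
Now search for $g_j\in\mathcal P$ with
$$\sum_j\|\mathsf D^*g_j-h_j\|_0<\frac1{2C'}.$$
Such functions exist if $\mathsf D$ is invertible. Conversely, they give
$$\|\phi\|_{s+4}\le2C'\Big(1+\sum_j\|g_j\|_0\Big)\|\mathsf D\phi\|_s,$$
so they certify invertibility and bound the inverse. From these data, the contraction mapping principle computes a rational $\delta>0$ with the following property: if $\|\Phi(a,\psi)\|_s<\delta$, then $\Phi(a',\cdot)$ has a zero whenever $|a'-a|<\delta$. Run through all such data, and list the ball $|a'-a|<\delta$ whenever all the required strict inequalities have been verified.

Every listed ball lies in the cscK cone. Conversely, let $(a_\infty,\psi_\infty)$ be a zero of $\Phi$. The same bounds and the same $h_j$, $g_j$ and $\delta$ work for all $(a,\psi)$ sufficiently $C^\infty$-close to it. Taking $(a,\psi)$ closer still, we get $\|\Phi(a,\psi)\|_s<\delta$ and $|a_\infty-a|<\delta$. So $a_\infty$ lies in a listed ball.
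\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, (ii) implies (i)]
List the rational balls in $\R^d$ whose intersection with the cube is mapped into one of the balls of Proposition \ref{prop:converse}. Each such containment is decidable, by Tarski's theorem. As $\theta\mapsto L_\theta$ is continuous, the union of the listed balls meets the cube exactly in $U$.
\end{proof}

\section{Examples and properties}\label{sec:examples}

\subsection{A universal variety}

\begin{corollary}\label{cor:universal}
For each $d$, there is one variety $Y$ which realises every effectively open subset of $[0,1]^d$ as in Theorem \ref{thm:main}.
\end{corollary}

\begin{proof}
Let $U_j$ be the set listed by the $j$th Turing machine, for $j\ge1$. Let $I_j$ be the open interval with centre $2^{-j}$ and radius $2^{-j-2}$. These intervals are disjoint, and $\bigcup_jU_j\times I_j$ is effectively open in $[0,1]^{d+1}$. Apply Theorem \ref{thm:main} to this set, and restrict to $\theta_{d+1}=2^{-j}$.
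\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
Take $d=2$ in Corollary \ref{cor:universal}. By restriction, $Y$ also realises every effectively open subset of $[0,1]$.

(i) The complement of the Mandelbrot set is effectively open. Indeed, it is the union over $j$ of the sets where the $j$th iterate of $0$ under $z\mapsto z^2+c$ has modulus greater than $2$.

(ii) The set $\bigcup_jI_j$ is effectively open and has infinitely many components. It would be definable if the cscK cone were.

(iii) Enumerate the algebraic numbers in $[0,1]$. Surround the $j$th by a rational interval of length less than $2^{-j}\delta'$, where $0<\delta'<\delta$ is rational.

(iv) Take the union of the $I_j$ over those $j$ for which the $j$th machine halts. The rational classes $L_{2^{-j}}$ form a computable sequence, and $(Y,L_{2^{-j}})$ is uniformly K-stable exactly for these $j$.
\end{proof}

\subsection{Valuative stability}
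The equivariant criterion of Dervan-Legendre does not detect the set $U$.

\begin{proposition}
Let $X$ be the double cover of $Y$ constructed in Section \ref{sec:proof}, and let $\theta$ be rational. Then $\beta(F)\ge0$ for every $T$-invariant dreamy prime divisor $F$ over $(X,L_\theta)$, with equality only if $F$ is of product type.
\end{proposition}

\begin{proof}
By \cite{DL}, $\beta(F)$ is a positive multiple of $\Mab(\phi)$, where $\phi$ is the $T$-equivariant integral test configuration of $F$. It is non-negative by \eqref{eq:M}, \eqref{eq:base} and Proposition \ref{prop:functional}. If it vanishes, then $\J(\phi_x)=0$ for all $x$, so $\phi$ is the test configuration of a convex function $f$. Its central fibre is irreducible, so $f$ is affine and the test configuration is a product.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} {\scshape K. Altmann and J. Hausen}, \emph{Polyhedral divisors and algebraic torus actions.} Math. Ann. 334 (2006), 557-607.

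\bibitem{ACGT} {\scshape V. Apostolov, D. Calderbank, P. Gauduchon and C. T\o nnesen-Friedman}, \emph{Hamiltonian 2-forms in K\"ahler geometry III: extremal metrics and stability.} Invent. Math. 173 (2008), 547-601.

\bibitem{AJL} {\scshape V. Apostolov, S. Jubert and A. Lahdili}, \emph{Weighted K-stability and coercivity with applications to extremal K\"ahler and Sasaki manifolds.} Geom. Topol. 27 (2023), 3229-3302.

\bibitem{AP} {\scshape C. Arezzo and F. Pacard}, \emph{Blowing up and desingularizing constant scalar curvature K\"ahler manifolds.} Acta Math. 196 (2006), 179-228.

\bibitem{BB} {\scshape R. Berman and B. Berndtsson}, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics.} J. Amer. Math. Soc. 30 (2017), 1165-1196.

\bibitem{BBJ} {\scshape R. Berman, S. Boucksom and M. Jonsson}, \emph{A variational approach to the Yau-Tian-Donaldson conjecture.} J. Amer. Math. Soc. 34 (2021), 605-652.

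\bibitem{BDL} {\scshape R. Berman, T. Darvas and C. H. Lu}, \emph{Regularity of weak minimizers of the K-energy and applications to properness and K-stability.} Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020), 267-289.

\bibitem{BT} {\scshape V. Blondel and J. Tsitsiklis}, \emph{The boundedness of all products of a pair of matrices is undecidable.} Systems Control Lett. 41 (2000), 135-140.

\bibitem{BHJ} {\scshape S. Boucksom, T. Hisamoto and M. Jonsson}, \emph{Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs.} Ann. Inst. Fourier 67 (2017), 743-841.

\bibitem{BJ1} {\scshape S. Boucksom and M. Jonsson}, \emph{Global pluripotential theory over a trivially valued field.} Ann. Fac. Sci. Toulouse Math. 31 (2022), 647-836.

\bibitem{BJ2} {\scshape S. Boucksom and M. Jonsson}, \emph{A non-Archimedean approach to K-stability, II: divisorial stability and openness.} J. Reine Angew. Math. 805 (2023), 1-53.

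\bibitem{BJ3} {\scshape S. Boucksom and M. Jonsson}, \emph{Measures of finite energy in pluripotential theory: a synthetic approach.} arXiv:2307.01697.

\bibitem{BJ4} {\scshape S. Boucksom and M. Jonsson}, \emph{On the Yau-Tian-Donaldson conjecture for weighted cscK metrics.} arXiv:2509.15016.

\bibitem{CC} {\scshape X. Chen and J. Cheng}, \emph{On the constant scalar curvature K\"ahler metrics (II): existence results.} J. Amer. Math. Soc. 34 (2021), 937-1009.

\bibitem{DZ1} {\scshape T. Darvas and K. Zhang}, \emph{A YTD correspondence for constant scalar curvature metrics.} arXiv:2509.15173.

\bibitem{DZ2} {\scshape T. Darvas and K. Zhang}, \emph{Understanding entropy using Aubin-Yau deformations.} arXiv:2610.21198.

\bibitem{Dav} {\scshape M. Davis}, \emph{Hilbert's tenth problem is unsolvable.} Amer. Math. Monthly 80 (1973), 233-269.

\bibitem{DL} {\scshape R. Dervan and E. Legendre}, \emph{Valuative stability of polarised varieties.} arXiv:2010.04023.

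\bibitem{Don} {\scshape S. K. Donaldson}, \emph{Scalar curvature and stability of toric varieties.} J. Differential Geom. 62 (2002), 289-349.

\bibitem{Fuj} {\scshape K. Fujita}, \emph{A valuative criterion for uniform K-stability of $\Q$-Fano varieties.} J. Reine Angew. Math. 751 (2019), 309-338.

\bibitem{IS} {\scshape N. Ilten and H. S\"u\ss}, \emph{Polarized complexity-1 $T$-varieties.} Michigan Math. J. 60 (2011), 561-578.

\bibitem{KLP} {\scshape J. Kim, C. LeBrun and M. Pontecorvo}, \emph{Scalar-flat K\"ahler surfaces of all genera.} J. Reine Angew. Math. 486 (1997), 69-95.

\bibitem{LS} {\scshape C. LeBrun and S. Simanca}, \emph{Extremal K\"ahler metrics and complex deformation theory.} Geom. Funct. Anal. 4 (1994), 298-336.

\bibitem{Li17} {\scshape C. Li}, \emph{K-semistability is equivariant volume minimization.} Duke Math. J. 166 (2017), 3147-3218.

\bibitem{Li22} {\scshape C. Li}, \emph{Geodesic rays and stability in the cscK problem.} Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022), 1529-1574.

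\bibitem{YL} {\scshape Y. Liu}, \emph{Openness of uniformly valuative stability on the K\"ahler cone of projective manifolds.} arXiv:2110.02795.

\bibitem{RS} {\scshape G.-C. Rota and G. Strang}, \emph{A note on the joint spectral radius.} Indag. Math. 22 (1960), 379-381.

\bibitem{TZ} {\scshape G. Tian and K. Zhang}, \emph{On the geometry of K-semistable manifolds.} arXiv:2612.01921.

\bibitem{Tru} {\scshape A. Trusiani}, \emph{A solution to the Yau-Tian-Donaldson conjecture through special Fujita approximations.} arXiv:2605.30063.

\bibitem{Tur} {\scshape P. Turakainen}, \emph{Generalized automata and stochastic languages.} Proc. Amer. Math. Soc. 21 (1969), 303-309.

\bibitem{Vak} {\scshape R. Vakil}, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces.} Invent. Math. 164 (2006), 569-590.

\end{thebibliography}

\end{document}
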